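\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}

\title{Local Flows for Deterministic Directed Edge Connectivity\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a minimum cut of any unweighted directed multigraph with $m$ arcs in time $m\log^{O(1)}m$. With integer capacities, $n$ vertices and minimum cut value $\lambda$, the time is $\tO(m+n\lambda)$. Henzinger, Rao and Wang obtained deterministic time $\tO(\alpha^4m)$ for directed graphs that are simple and $\alpha$-balanced. We remove both hypotheses, at the price of a larger power of the logarithm. For general directed graphs, near-linear time was known only with randomization.

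The algorithm first routes a little flow from every vertex to a small set of sinks. In the residual graph each vertex acts as a sink with capacity proportional to its size, and yet every cut keeps its value. Exact connectivity tests therefore become local.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph with $n$ vertices and $m$ arcs. Its edge connectivity $\lambda$ is the least number of arcs leaving a nonempty proper subset of $V$. If the arcs have capacities, $\lambda$ is the least total capacity leaving such a set. For simple undirected graphs, Kawarabayashi and Thorup~\cite{KT} showed how to compute $\lambda$ deterministically in near-linear time. Henzinger, Rao and Wang~\cite{HRW} made their algorithm faster and extended it to simple directed graphs that are \emph{$\alpha$-balanced}, meaning that each direction holds at least a $1/\alpha$ fraction of the arcs across any cut. Their running time is
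\[
O(\alpha^2m\log^2m\,(\log\log m)^2+\alpha^4m\log^2m).
\]
This is near-linear only when $\alpha$ is polylogarithmic, and a strongly connected graph may have $\alpha=\Theta(m)$.

The undirected problem has since been settled: Gholami and Hajiaghayi~\cite{GH} solve it in deterministic linear time, even with weights. For directed graphs, Fleischmann, Li, Saranurak and Wang~\cite{FLSW} reduce minimum cut to maximum flows of total size $\tO(m)$. With the recent flow algorithm of~\cite{NL}, this gives time $\tO(m)$ for polynomially bounded capacities. Both the reduction and the flow algorithm are randomized, and the answer is correct only with high probability. The best deterministic bounds in the literature for general directed graphs are $\tO(\lambda m)$, by Gabow~\cite{Gabow}, and $\tO(nm)$, by Hao and Orlin~\cite{HO}.

We show that neither balance, simplicity nor randomness is needed. \emph{A minimum cut of a directed graph with positive integer capacities can be found deterministically in time $\tO(m+n\lambda)$} (Theorem~\ref{thm:main}). An unweighted multigraph has $m\ge n\lambda$, so there the time is $\tO(m)$. The algorithm is combinatorial. Apart from basic data structures, it uses only dynamic trees and dynamic minimum spanning forests as black boxes.

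The result has two limitations. The exponent of the logarithm is large, so for simple graphs with constant $\alpha$ the bound of~\cite{HRW} remains smaller. Also, we do not reach near-linear time for large capacities. That would give a deterministic near-linear algorithm for minimum $s$-$t$ cut (see the end of Section~\ref{sec:time}).

\medskip\noindent{\bf Exact local flows.}
The flow procedures of~\cite{OZ,HRW} are local because every vertex is a sink with capacity proportional to its degree, so a small supply cannot spread far. Such artificial sinks change the values of the cuts. This is acceptable when one looks for low conductance or for an approximation, but not here. We obtain the sinks from a real flow instead. Suppose every vertex sends a small amount to a set $T$. In the residual graph a vertex can absorb supply by taking back what it sent, and every cut avoiding $T$ keeps its value. Reusing a residual graph in this way is in the spirit of~\cite{HO}.

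Two things are then needed. The first is a small set $T$ that can receive flow from everywhere. Random vertices will not do, since most vertices may have almost no incoming capacity. We construct $T$ by a clustering that treats closed walks as undirected edges and leaves an acyclic remainder.

The second is a way to find $F$ augmenting paths in a region with $N$ vertices and $m'$ arcs in time $\tO(m'+NF)$, while the region is still being discovered. Karger and Levine~\cite{KL} reached this bound for undirected graphs by sampling. Li~\cite{Li} reached it for directed graphs, with randomization and up to a subpolynomial factor, by introducing \emph{balancing weights} (see also~\cite{LW}). Our labels, lengths and energy function are his, adapted to capacities. In place of his sampling and dynamic cut structures, we use sparse subgraphs that are corrected only when a search shows them to be wrong.

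\medskip\noindent{\bf Other Previous Work.}
Henzinger, Li, Rao and Wang~\cite{HLRW} gave the first deterministic near-linear algorithm for weighted undirected graphs. Randomized exact algorithms for directed graphs before~\cite{FLSW} include~\cite{CQ,Cen}, and almost-linear approximation schemes appear in~\cite{Q,Mos}. A single maximum flow can be computed deterministically in time $m^{1+o(1)}$~\cite{vdB}.

Several of our steps adapt familiar ideas. These are the logarithmic method~\cite{BS}, greedy online assignment~\cite{ANR}, locally optimal load balancing~\cite{SW} and greedy tree packing~\cite{Thorup}. Lemma~\ref{lem:pins} is a combinatorial relative of the entropy argument for the cut-matching game in~\cite{KKOV}.

\medskip\noindent{\bf Organization of Paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:flow} gives the flow algorithm and its analysis. Section~\ref{sec:sinks} selects the sinks, and Section~\ref{sec:inner} gives the inner procedure, which tests one vertex locally. Section~\ref{sec:time} puts the parts together.

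\section{Preliminaries and notations}\label{sec:prelim}

We merge parallel arcs of the input, delete loops, and write $c(u,v)$ for the capacity from $u$ to $v$. Functions on vertices or pairs extend to sets by summation. Let $\out(X)=c(X,V\setminus X)$, and let $\deg(v)$ be the number of arcs incident to $v$. We assume $m\ge n\ge2$, since a vertex without outgoing arcs gives $\lambda=0$. To \emph{push} an amount from $u$ to $v$ is to subtract it from the residual capacity of $(u,v)$ and add it to that of $(v,u)$.

Most of the paper concerns a decision problem. We are given a root $r$ and an integer $k\ge1$, and all capacities are at most $k$. A \emph{small set} is a nonempty $X\subseteq V\setminus\{r\}$ with $\out(X)<k$. We must find a small set or conclude that there is none. The \emph{size} of a vertex is $\mu(v)=k+\deg(v)$, and $M=\mu(V)=nk+2m$. The notation $\tO$ hides factors polylogarithmic in $M$, or in $m+n\lambda$ for the main theorem. We work on a word RAM, and all numbers that we compute have logarithmically many bits.

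We use the following deterministic tools.
\begin{itemize}
\item With dynamic trees, a nonnegative flow on $m$ arcs can be made acyclic, by cancelling flow around cycles, in time $O(m\log m)$~\cite{ST}.
\item Suppose $c(u,v)+c(v,u)$ is an integer for all pairs, and call a pair \emph{fractional} if $c(u,v)$ is not an integer. In time $O(m\log m)$ one can push flow around cycles so that the fractional pairs form a forest. To do so, insert these pairs into a dynamic forest. Whenever one closes a cycle, push the least fractional part around the cycle and drop the pairs that become integral~\cite{KP}.
\item A minimum spanning forest can be maintained under edge insertions and deletions in polylogarithmic amortized time~\cite{HDT}.
\end{itemize}

\section{Flow Algorithm}\label{sec:flow}

The flow algorithm works on a residual network with a source $s$. All vertices are initially \emph{closed}. There are two operations.
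\begin{itemize}
\item \emph{Open}$(v)$ makes $v$ open. It may be called when all capacities into and out of $v$ are integers.
\item \emph{Augment} may be called once $s$ is open. It finds a simple residual path from $s$ through open vertices to a closed vertex, and pushes one unit along it. If there is no such path it reports failure, and no further operations follow.
\end{itemize}
Between operations, the caller may change capacities between closed vertices.

\begin{theorem}\label{thm:flow}
Suppose we are given upper bounds $N$ on the number of opened vertices, $m'$ on the sum of their numbers of neighbors, $F$ on the number of calls to Augment, and $U$ on $c(u,v)+c(v,u)$. Then the operations can be performed deterministically in total time $(m'+NF)\log^{O(1)}(2m'NFU)$.
\end{theorem}

The search for a path examines only a sparse subgraph. When it gets stuck, it raises the labels of the vertices it has reached. We arrange that at such a moment the arcs entering the reached set outweigh those leaving it. Raising the labels then releases energy, which pays for re-examining arcs.

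Let $L$ be the least power of two that is at least $C_0\log_2(2m'NFU)$, where $C_0\ge2^{10}$ is a sufficiently large constant. In this section $\tO$ hides powers of $L$. Put
\[
\phi=L^{-3},\qquad \kappa=L^{-34},\qquad \gamma=\kappa/9,\qquad \eps=L^{-35}.
\]

\subsection{Sketches}

Let $K$ be a simple bipartite graph with $|K|$ edges. We call its vertices left and right \emph{nodes}. The volume $\vol(S)$ of a set of nodes is the sum of their current degrees. A \emph{sparse cut} is a partition of the nodes into two nonempty sides such that the number of crossing edges is at most $\phi$ times the smaller volume. Given a subgraph $H$, a nonempty set $A$ of left nodes is \emph{deficient} if
\[
\vol(A)\le\tfrac23|K|\qquad\text{and}\qquad\vol(\Gamma_H(A))\le(1+\kappa)\vol(A).
\]
Here $\Gamma_H(A)$ is the set of neighbors of $A$ in $H$, and volumes are taken in $K$. The following lemma is proved in Section~\ref{sec:sketch}.

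\begin{lemma}\label{lem:sketch}
Let $K$ start with $p$ nodes and at most $2^{L-3}$ edges, and let it undergo deletions of sets of edges. Isolated nodes are dropped. Suppose all other degrees always lie between $d_0=d/L^2$ and $d$. We can maintain a subgraph $H$ of maximum degree $\tO(1)$, called a \emph{sketch}, which is at any time either \emph{overloaded} or \emph{ready}, with these properties.
\begin{enumerate}
\item If $H$ is overloaded, we can find a sparse cut.
\item If $H$ is ready and $A$ is deficient, then Repair$(A)$ either changes $H$, or finds a sparse cut whose sides both have volume at least $\vol(A)/2$.
\end{enumerate}
Finding a sparse cut with smaller side $S$ takes time $\tO(\vol(S))$. All other work takes time $\tO(d(p+z))$, where $z$ counts the edges that belong to $H$ when they are deleted. The sum of $\vol(A)$ over the repairs that change $H$ obeys the same bound.
\end{lemma}

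\subsection{The search}

\noindent{\bf Labels and lengths.}
We store the residual graph on the open vertices as a multigraph, so the capacity of a pair may be spread over parallel arcs. \emph{Open}$(v)$ creates one arc for each ordered pair of positive capacity between $v$ and another open vertex. An open vertex is an \emph{exit} if it has positive capacity to a closed vertex. Each open vertex keeps a list of such pairs.

Every open vertex has a label $y(v)\in[0,2^L]$, initially $0$. An arc $e=(u,v)$ has \emph{gap} $g(e)=y(v)-y(u)$ and \emph{length}
\[
\ell(e)=1/c(e)+\max(g(e),0).
\]
Its \emph{class} is its length rounded down to $1+\log_2(1/\eps)$ significant bits. There are at most $\chi=(2L+1)/\eps$ classes.

\medskip\noindent{\bf Batches and pieces.}
New arcs enter a queue, from which they are inserted one at a time. Let $2^i$ be the largest power of two dividing $j$. The $j$-th insertion dissolves the batches of levels below $i$, and builds a \emph{batch} of level $i$ from their remaining arcs and the new one. Thus there is at most one batch of each level $i$, and it has at most $2^i$ arcs.

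To build the batch, merge its parallel arcs and put $d=\lfloor2^i/(\chi N)\rfloor$. If $d<L^5$, its arcs are \emph{loose} and are simply listed at their tails. Otherwise the arcs of each current class form a \emph{piece}, which is a simple bipartite graph defined as follows. Divide the arcs of the class that leave a vertex into groups of $d$, the last possibly smaller, and make each group a \emph{tail node} of that vertex. Form \emph{head nodes} from the entering arcs in the same way. Each arc joins its tail node to its head node. The number of nodes in the batch is at most
\begin{equation}\label{eq:nodes}
2\cdot2^i/d+2\chi N\le4\cdot2^i/d\le8\chi N .
\end{equation}

Each piece has two sketches: $H^+$, with the tail nodes on the left, and $H^-$, with the head nodes on the left. Each node has a timer, set to $0$ when the batch is built. Three rules remove nodes from a piece.
\begin{itemize}
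\item \emph{Peeling.} A node of degree less than $d_0=d/L^2$ is removed and its arcs are queued. This rule is applied exhaustively before the sketches are built or are told of a deletion.
\item \emph{Splitting.} When a sketch finds a sparse cut, the side of smaller volume is removed. It becomes a new piece of the same batch and class, with new sketches and its old timers. The crossing arcs are queued.
\item \emph{Expiry.} In a piece of class $\ell_0$, a node whose timer reaches $\eps\ell_0$ is removed and its arcs are queued.
\end{itemize}
Since pieces are simple, a nonempty piece $K$ has at least $d_0$ nodes on each side. Hence $|K|\ge d_0^2\ge6d$.

\medskip\noindent{\bf Stability.}
A search grows a tree from $s$, with vertex set $R$. A node is \emph{reached} if its vertex is in $R$. For a piece $K$, let $a$ and $b$ be the volumes of the reached tail nodes and the reached head nodes. Then $b-a$ is the number of arcs of $K$ entering $R$ minus the number leaving $R$.

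If $a\le|K|/2$, the piece is \emph{early} and its reached nodes are \emph{active}. Otherwise it is \emph{late} and its unreached nodes are active. Let $\sigma$ be the volume of the active nodes. Every arc of $K$ that enters or leaves $R$ has an active end. The piece is \emph{stable} if
\[
b-a\ge\gamma\sigma .
\]
An unstable piece with ready sketches is \emph{probed}, as follows. We use the inequality $(1+\gamma)/(1-\gamma)\le1+\kappa/3$.

If $K$ is early, instability gives $b<(1+\kappa/3)a$, so $\sigma\le3a$. Let $A$ be the set of reached tail nodes. If $A$ is deficient for $H^+$, call Repair$(A)$. Otherwise extend the tree by arcs of $H^+$ to all of $\Gamma_{H^+}(A)$. This increases $b$ by at least $2\kappa a/3$.

If $K$ is late, put $\bar a=|K|-a$ and $\bar b=|K|-b$. Instability gives $\bar a<(1+\kappa/3)\bar b$, so $\sigma\le3\bar b$. Let $A$ be the set of unreached head nodes that have no reached neighbor in $H^-$. If $\vol(A)\le(1-\kappa/3)\bar b$, extend the tree by arcs of $H^-$ to all the other unreached head nodes. This increases $b$ by at least $\kappa\bar b/3$. Otherwise,
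\[
\vol(\Gamma_{H^-}(A))\le\bar a\le(1+\kappa)\vol(A).
\]
If $\vol(A)>\frac23|K|$, shrink $A$ until its volume lies between $\frac12|K|$ and $\frac23|K|$. As $\bar a<|K|/2$, the set $A$ is now deficient for $H^-$, and we call Repair$(A)$.

Apart from the repair, a probe takes time $\tO(\sigma/d)$. It ends either in a repair with $\vol(A)=\Omega(\sigma)$, or in an \emph{expansion} that increases $b$ by at least $\max(\gamma\sigma,d_0)$.

\begin{center}\fbox{\parbox{0.94\textwidth}{
{\bf Algorithm 1: Augment.} Start with $R=\{s\}$ and repeat the following. Perform splits and insertions until all sketches are ready and the queue is empty. Then take the first step that applies.
\begin{enumerate}
\item If $R$ contains an exit, push one unit along the tree path to the exit and on to a closed vertex. Remove all arcs of the tree path from their batches at once. Queue those that still have positive capacity, queue a new reverse arc of capacity $1$ for each arc of the tree path, and return.
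\item If a loose arc leaves $R$, add it to the tree.
\item If some piece is unstable, probe it.
\item Raise the labels of all vertices in $R$ and the timers of all active nodes at unit rate, until a node expires or $y(s)=2^L$. In the latter case report failure.
\end{enumerate}}}\end{center}

If a tree arc is merged with parallel arcs, the merged arc takes its place in the tree. Each piece stores its reached nodes and its unreached nodes in two heaps ordered by timer, each with a common offset. A global heap gives the next expiry, and the labels in $R$ share an offset. Thus step 4, and marking or unmarking one node, take time $\tO(1)$.

\subsection{Analysis of the search}

Let $B=2m'+NF$. At most $B$ arcs are ever created, so at most $B$ merges of two arcs occur. The \emph{energy} of an arc with capacity $c$ and gap $g$ is $-cg$ if $g\le0$, and $-\ln(1+cg)$ if $g\ge0$. It is at least $-2L$, and its derivative in $g$ is $-1/\ell(e)$.

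\begin{lemma}\label{lem:energy}
Expiry queues at most $12BL/(\gamma\eps)$ arcs in total. Failure is reported only if there is no residual path from $s$ to an exit.
\end{lemma}
\begin{proof}
Capacities from open to closed vertices never increase, and no labels are raised while $R$ contains an exit. Hence every exit has label $0$.

We first bound the increases of the total energy. The arcs created by \emph{Open}$(v)$ have nonnegative gap, because $y(v)=0$ and the tail of a new arc into $v$ was an exit. They add no positive energy. Merging two arcs adds at most $2L$. A unit push from $u$ to $v$ changes $\sum_ec(e)\max(-g(e),0)$ by $y(v)-y(u)$, and along a tree path to an exit these changes sum to $-y(s)\le0$. The logarithmic terms rise by at most $2L$ per arc of the path. So all increases together are at most $4BL$. The total energy starts at $0$ and is at least $-2BL$, so all decreases together are at most $6BL$.

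Now consider step 4. No loose arc leaves $R$, so no loose arc gains energy. An arc in a piece of class $\ell_0$ has kept its capacity since its batch was built, and its gap has changed by at most the sum of two timers. Its length therefore lies between $(1-2\eps)\ell_0$ and $(1+3\eps)\ell_0$, and $|\ell_0/\ell(e)-1|\le3\eps$. The piece is stable, and at most $\sigma$ of its arcs enter or leave $R$. So its energy falls at rate at least
\[
\frac{b-a-3\eps\sigma}{\ell_0}\ \ge\ \frac{\gamma\sigma}{2\ell_0}.
\]
Share this decrease among the active nodes in proportion to their degrees. Degrees only fall, so a node that expires with degree $x$ has received at least $x\gamma\eps/2$. This proves the first claim.

If there is a path from $s$ to an exit, then $y(s)$ is at most the sum of the positive energies along it, because capacities are at least $1$. All positive energies sum to at most $4BL+2BL<2^L$.
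\end{proof}

\begin{lemma}\label{lem:insert}
There are $\tO(B)$ insertions. For a batch of level $i$, the smaller sides of all its splits have total volume at most $2^{i+1}L$.
\end{lemma}
\begin{proof}
We argue while at most $2^{L-3}$ insertions have been made, so that Lemma~\ref{lem:sketch} applies. When an end of an arc lies on the smaller side of a split, either the arc leaves the batch or the volume of its piece at least halves. This gives the second claim.

By this bound and \eqref{eq:nodes}, splitting and peeling queue at most
\[
\phi\,2^{i+1}L+4d_02^i/d=6\cdot2^i/L^2\le2^i/(2L)
\]
arcs of the batch. The first $j$ insertions build at most $j/2^i$ batches of level $i$, and there are at most $L$ levels. So these two rules account for at most $j/2$ of those insertions. The others concern new arcs, arcs of augmenting paths, and arcs queued by expiry. Hence $j=\tO(B)$ by Lemma~\ref{lem:energy}. For large $C_0$ this is less than $2^{L-3}$, so that limit is never reached.
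\end{proof}

Deleting an arc of a sketch costs $\tO(d)$. The next lemma will show that an augmenting path deletes few such arcs.

\begin{lemma}\label{lem:expand}
If a piece loses $x$ arcs during one search, it is expanded $\tO(1+x/d)$ times in that search.
\end{lemma}
\begin{proof}
The quantity $\ln(|K|-b+d_0)-\ln(b+d_0)$ lies in $[-L,L]$. It does not increase when $R$ grows, and it increases by at most $1/d_0$ per lost arc. An early expansion raises $b$ by at least $\gamma(b+d_0)/2$, and a late one raises it by at least $\gamma(|K|-b+d_0)/2$. In both cases the quantity falls by at least $\gamma/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Lemma~\ref{lem:energy} gives correctness. By Lemma~\ref{lem:insert}, the sum of $2^i$ over all batches is $\tO(B)$. So is the sum of $dp$ over all pieces ever created, where $p$ is the initial number of nodes. This pays for building batches and for finding and applying sparse cuts.

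Next we bound the terms $dz$ of Lemma~\ref{lem:sketch}. Removed nodes contribute $\tO(p)$ to $z$, since sketches have degree $\tO(1)$. For the same reason, the path of the search that creates a piece contributes $\tO(p)$.

Consider any later search. Arcs never join an existing piece, so every path arc in the piece entered the tree in an expansion of that piece. The arcs of one expansion lead from previously reached vertices to new ones, so a tree path contains at most one of them. By Lemma~\ref{lem:expand}, the path contributes $\tO(d+x)$ to $dz$. The terms $x$ sum to $\tO(B)$. The piece had at least $d/L^2$ nodes when the search began, so by \eqref{eq:nodes} the terms $d$ sum to $\tO(N)$ per search. Thus all sketches cost $\tO(B)$, and so do all probes that end in a repair.

A probe that ends in an expansion takes time $\tO(1)$ per newly reached node. Finally, there are $\tO(N)$ nodes and loose arcs at any time. Marking, scanning and unmarking them costs $\tO(N)$ per search, plus $\tO(1)$ for each one created.
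\end{proof}

\subsection{Construction and analysis of sketches}\label{sec:sketch}

We now prove Lemma~\ref{lem:sketch}. Put
\[
\xi=L^{-7},\qquad q=L^{11},\qquad \tau=L^{-70},\qquad \beta=d/L^{26},\qquad \omega=d/L^{73}.
\]
The sketch consists of the edges that carry a \emph{pin} or a \emph{pointer}. Pins have weight $\beta$ and are placed by Repair. Pointers have weight $\omega$ and move so as to even out the weight on the right. An edge may carry several pointers.

\medskip\noindent{\bf Pins.}
Let $I=\lceil\log_2p\rceil<L$. Every pin has a rank in $\{0,\dots,I\}$. A pin is \emph{lost} if its edge is deleted, and we count lost pins one at a time. Whenever the count becomes a multiple of $2^{I-j}$, all pins of rank $j$ are discarded and a new \emph{epoch} of rank $j$ begins. Thus each epoch of rank $j+1$ lies within an epoch of rank $j$.

A left node may place at most $q$ pins of rank $j$ in one epoch of rank $j$. The \emph{rank} of the node is the least $j$ for which it has not used up this quota. Lemma~\ref{lem:pins} shows that this $j$ exists. When a node places a pin, it will have at least $\xi d$ eligible neighbors. It chooses the one that has received the fewest pins of this rank in the current epoch.

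We bound the number of pins at a right node. Fix an epoch, and let $Y_t$ be the set of right nodes that receive at least $t$ of its pins. A pin that raises a count above $t$ comes from a left node with at least $\xi d$ neighbors in $Y_t$. There are at most $|Y_t|/\xi$ such nodes, and hence at most $q|Y_t|/\xi$ such pins. So $|Y_{t+2q/\xi}|\le|Y_t|/2$, and all counts stay below $2qL/\xi$. Summing over ranks, every node has at most $L^{21}$ pins. \emph{Their weight is at most $\phi d_0$, which is at most $\phi$ times the degree of the node.}

\medskip\noindent{\bf Pointers.}
Each left node holds enough pointers to make its total weight equal to its degree, rounded down to a multiple of $\omega$. The \emph{load} of a right node $v$ is $w_v/D_v$, where $w_v$ is its total weight and $D_v$ is its degree rounded up to a multiple of $\omega$. Suppose a left node has a pointer to $v$, and has a neighbor whose load is smaller than that of $v$ by more than $\tau$. Then we move the pointer to that neighbor. The sketch is \emph{settled} when no such move exists. A settled sketch is overloaded if some load exceeds $1+\kappa$, and is ready otherwise.

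\begin{lemma}\label{lem:load}
In a settled sketch all loads are at most $2$, even if some pointers are missing. If the sketch is overloaded, a sparse cut can be found in the time claimed in Lemma~\ref{lem:sketch}.
\end{lemma}
\begin{proof}
Let $\theta$ be the largest load, and let $Z_i$ be the set of right nodes with load at least $\theta-i\tau$. Volumes are less than $2^L$, so some $i<4L/\kappa$ has $\vol(Z_{i+1})\le(1+\kappa/4)\vol(Z_i)$. Note that $i\tau\le\kappa/2$.

Let $A$ be the set of left nodes with a pointer into $Z_i$, and let $\bar A$ be the set of other left nodes. All neighbors of $A$ in $K$ lie in $Z_{i+1}$. Let $x$ be the weight of the pins between $\bar A$ and $Z_i$. Then $x\le\phi\min(\vol(\bar A),\vol(Z_i))$. Counting the weight at $Z_i$ gives $(\theta-\kappa/2)\vol(Z_i)\le\vol(A)+x$. So the number of edges leaving $A\cup Z_{i+1}$ is
\[
\vol(Z_{i+1})-\vol(A)\le x-(\theta-1-3\kappa/4)\vol(Z_i).
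\]
This number is nonnegative, so $\theta\le1+\kappa+\phi\le2$.

If $\theta>1+\kappa$, the same inequality shows that the cut is sparse and that $\vol(\bar A)\ge x\ge\kappa\vol(Z_i)/4$. Both sides then have volume at least $\kappa\vol(Z_{i+1})/8$. We keep the right nodes sorted by load, so the cut is found in time $\tO(\vol(Z_{i+1}))$. If the side containing $\bar A$ is the smaller one, then $|K|=O(\vol(Z_{i+1}))$, and we can afford to list it.
\end{proof}

To process a deletion, we remove lost, discarded and surplus weights, update the values $D_v$, and settle. We then add the missing pointers one at a time, settling after each. A new pin replaces $\beta/\omega$ pointers of its left node, and again we settle.

Call it a \emph{change} when a pin or pointer is added or removed, or when some $D_v$ drops. By Lemma~\ref{lem:load}, a change increases $\sum_vw_v^2/D_v$ by $\tO(d)$. A move decreases this sum by at least $2\omega\tau-2\omega^2/d_0\ge\omega\tau$. So there are $\tO(1)$ moves per change, amortized. Each left node keeps its neighbors and its pointers in heaps ordered by load, so a move or a change takes time $\tO(d)$. If $P$ pins are ever placed, there are $\tO(p+z+P)$ changes. Maintaining the pointers therefore costs $\tO(d(p+z+P))$.

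\medskip\noindent{\bf Repair.}
Let $A$ be deficient, and put $Z=\Gamma_H(A)$ and $S=A\cup Z$. Count the edges of $K$ from $A$ to nodes outside $Z$, and call this number $x$.

Suppose $x\le\phi\vol(A)/8$. The number of edges leaving $S$ is $2x+\vol(Z)-\vol(A)\le\phi\vol(A)/2$. Both sides have volume at least $\vol(A)/2$, because $\vol(A)\le\frac23|K|$. We return this sparse cut.

Otherwise, for some $j$, at least $2\xi d|A|$ of the $x$ edges start at nodes of rank $j$. We build a matching $\mathcal M$ of new pins of rank $j$. Go through the nodes of $A$ of rank $j$. A neighbor is eligible if it is outside $Z$ and not yet matched, and a node with at least $\xi d$ eligible neighbors places a pin. At the end, each unmatched node of rank $j$ in $A$ has fewer than $\xi d$ eligible neighbors. So $2\xi d|A|\le2d|\mathcal M|+\xi d|A|$, and hence
\begin{equation}\label{eq:match}
|\mathcal M|\ge\xi|A|/2,\qquad |S|\le|A|+2d|A|/d_0\le6L^9|\mathcal M|.
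\end{equation}

Few older pins leave $S$. Before the repair, all the weight of $A$ went to $Z$, and all loads were at most $1+\kappa$. So the weight between $Z$ and the left nodes outside $A$ was at most
\[
\big((1+\kappa)^2(1+\tau)-(1-\tau)\big)\vol(A)\le3\kappa d|A|.
\]
Therefore
\begin{equation}\label{eq:block}
\text{the number of older pins leaving $S$ is at most }3\kappa d|A|/\beta\le|\mathcal M|/2.
\end{equation}

\begin{lemma}\label{lem:pins}
An epoch of rank $j$ places at most $q\,2^{I-j-1}$ pins. Consequently every left node always has a rank, and $P=\tO(p+z)$.
\end{lemma}
\begin{proof}
We use induction on $j$. At most $2^{I-j}$ left nodes place pins in the epoch. This is clear for $j=0$. For $j>0$, each such node has placed $q$ pins in the enclosing epoch of rank $j-1$, so it follows from the induction hypothesis.

Let $\mathcal M_1,\dots,\mathcal M_t$ be the matchings of the epoch so far, with sets $S_1,\dots,S_t$, and put $T=\sum_i|\mathcal M_i|$. We may assume $T\ge4\cdot2^{I-j}$. Call a pin of $\mathcal M_i$ \emph{good} if it is not lost and none of $S_{i+1},\dots,S_t$ separates its ends. At most $2^{I-j}$ pins are lost in the epoch, so by \eqref{eq:block} at least $T/4$ pins are good.

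Start with one cell containing all nodes, and refine the cells by $S_t,S_{t-1},\dots,S_1$ in this order. Just before $S_i$ is applied, every good pin of $\mathcal M_i$ has both ends in one cell. Suppose a cell $C$ contains $x_{i,C}>0$ of these pins. They form a matching, so $C\cap S_i$ and $C\setminus S_i$ both have at least $x_{i,C}$ nodes. For each of their left ends, the natural logarithm of the size of its cell falls by at least
\[
\ln\Big(1+\frac{x_{i,C}}{|C\cap S_i|}\Big)\ge\frac{x_{i,C}}{2|C\cap S_i|}.
\]
For one node these decreases sum to at most $\ln p\le L$. By the Cauchy--Schwarz inequality and \eqref{eq:match},
\[
2^{I-j}L\ \ge\ \sum_{i,C}\frac{x_{i,C}^2}{2|C\cap S_i|}\ \ge\ \frac{(T/4)^2}{2\sum_i|S_i|}\ \ge\ \frac{T}{192L^9}.
\]
Hence $T\le192L^{10}2^{I-j}\le q\,2^{I-j-1}$.

In particular no node uses up its quota at rank $I$. There are at most $1+z/2^{I-j}$ epochs of rank $j$, which gives the bound on $P$.
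\end{proof}

Apart from settling, Repair$(A)$ takes time $\tO(\vol(A))$. By \eqref{eq:match}, the repairs that change $H$ have total volume $\tO(dP)$. This completes the proof of Lemma~\ref{lem:sketch}.

\section{The sink selection framework}\label{sec:sinks}

We return to the decision problem. Let $\Lambda=\lceil2\log_2n\rceil$. After multiplying $k$ and all capacities by $96\Lambda$, we may assume that $h=k/(96\Lambda)$ is an integer. The sizes $\mu(v)$ and their sum $M$ refer to the new value of $k$.

\begin{theorem}\label{thm:sinks}
Let $Q^*$ be the least power of two that is at least $M$. In deterministic time $\tO(M)$ we can either find a small set, or compute the following for every $Q\in\{1,2,4,\dots,Q^*\}$:
\begin{enumerate}
\item a set $T_Q\ni r$ with $|T_Q|-1=\tO(M/(Qk))$, where $T_{Q^*}=\{r\}$;
\item an integer $W_Q=\tO(Q)$ and an integral flow $0\le f_Q\le W_Q\,c$, whose net outflow is $\mu(v)$ at every $v\notin T_Q$.
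\end{enumerate}
\end{theorem}

The theorem would be easy in an acyclic graph where every vertex other than $r$ has outgoing capacity $\Omega(k)$. We would forward the supply in topological order, and declare a sink wherever more than $Qk$ units meet. The clustering below reduces the general case to this one.

\subsection{Finding clusters}

We maintain a partition of $V$ into \emph{clusters}, each with a distinguished vertex, its \emph{hub}. The set $\{r\}$ is always a cluster. Every other cluster is either a \emph{trap} or \emph{ordinary}. A \emph{link} of a cluster is a path in $G$ that starts at the hub and has only its last vertex outside the cluster. We regard a link as an arc between clusters. Between phases, traps have no links, each ordinary cluster has at least $k/2$ links, and the links form an acyclic graph. Initially every vertex other than $r$ is a trap by itself.

\begin{center}\fbox{\parbox{0.94\textwidth}{
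{\bf Algorithm 2: One phase.} Phases are repeated while there is a trap.
\begin{enumerate}
\item While some ordinary cluster has at least $16h$ links into a single trap, merge it into that trap and retire its links. The trap keeps its hub.
\item For each trap, open its vertices and call \emph{Augment} $k$ times with the hub as the source. If a call fails, return the set reachable from the hub in the residual graph. Otherwise decompose the flow into $k$ links.
\item Extract \emph{circuits} as described below. A cluster that lies on at least $16h$ of them is \emph{spent}.
\item Partition the spent clusters as described below. Each part becomes a new trap, with the hub of any member, and its links are retired. Old traps that are not spent become ordinary.
\end{enumerate}}}\end{center}

A set returned in step 2 is small, because its outgoing capacity equals the number of successful calls. The links made in one phase together respect the capacities of $G$, since different traps use arcs with different tails. Their total length is at most $nk$.

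\medskip\noindent{\bf Circuits.}
At the start of step 3 all current links are unused, and only $\{r\}$ is \emph{finished}. We maintain a walk along links. Whenever it is empty, we restart it at any unfinished cluster. Let $C$ be its last cluster, and take the first case that applies.
\begin{itemize}
\item[(a)] If $C$ is finished, remove it from the end of the walk. The link by which it was entered, if any, is \emph{kept} if its tail is unfinished, and is retired otherwise.
\item[(b)] If $C$ has an unused link that does not lead to the latest trap on the walk, append this link. Suppose its head is unfinished, and is either a trap occurring for the second time or an ordinary cluster occurring for the third time. Then cut off the closed walk that starts at the first occurrence. This closed walk is a circuit, and its links are retired. Any cluster that becomes spent is declared finished.
\item[(c)] Otherwise declare $C$ finished and retire its unused links.
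\end{itemize}
If the links of each cluster are grouped by their heads, this takes linear time.

\medskip\noindent{\bf Parts.}
Cut each circuit into segments at its visits to spent clusters. Let $J$ be the undirected multigraph on the spent clusters with one edge for each segment that joins two different ones. Step 4 applies the following lemma to $J$.

\begin{lemma}\label{lem:parts}
Let $J$ be a multigraph on $\nu\le n$ vertices. In time $\tO(|E(J)|+h\nu)$ we can partition its vertices into some number $t'$ of parts, with at most $4ht'$ edges between parts. For each part we also find $h$ trees in $J$, each containing the whole part, so that every edge lies in $O(\log^2n)$ trees overall.
\end{lemma}
\begin{proof}
Let $Y$ be a connected component. A single vertex forms a part. Otherwise give the edges of $J[Y]$ weight $0$, and repeat $h$ times: list a minimum spanning tree and add $1$ to the weights of its edges. A dynamic minimum spanning forest does this in time $\tO(|E(J[Y])|+h|Y|)$.

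Let $n_j$ be the number of components formed on $Y$ by the edges of final weight less than $j$. Since $n_0=|Y|$, some $j\le\log_2|Y|$ has $n_j\le2n_{j+1}$. Each tree had fewer than $n_j$ edges of weight at least $j$ when it was listed. An edge of final weight more than $j$ was once listed with weight $j$, so there are at most $2hn_{j+1}$ such edges.

Divide $Y$ into the $n_{j+1}$ components of the edges of final weight at most $j$. At most $4h(n_{j+1}-1)$ edges join different components. Make the largest component a part, and recurse on the others. In each listed tree, the edges that had weight at most $j$ at the time connect this part, by minimality of the tree. The component of these edges that contains the part is one of its $h$ trees. An edge lies in at most $j+1$ of them.

The recursion has depth at most $\log_2n$, and the terms $n_{j+1}-1$ sum to at most $t'$.
\end{proof}

\subsection{Analysis}

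\begin{lemma}\label{lem:phases}
There are at most $\Lambda$ phases, they preserve the stated properties of the links, and they take time $\tO(M)$.
\end{lemma}
\begin{proof}
A kept link leads to a cluster that finished before its tail. So the links left after a phase form an acyclic graph.

Before a link is appended, the walk visits each trap at most once and each ordinary cluster at most twice. An unspent cluster therefore loses at most $2(16h-1)$ links to circuits. When it finishes, at most one of its links is on the walk, and all its unused links lead to the latest trap. For an ordinary cluster there are fewer than $16h$ of these, by step 1. For a trap there are none, since it is itself the latest trap. Thus an unspent cluster loses fewer than $48h$ links per phase, and at most $48h\Lambda=k/2$ links in $\Lambda$ phases.

Every circuit contains two different traps. If it closes at a trap, it also contains the latest trap, which is different by rule (b). If it closes at an ordinary cluster, it consists of two closed walks. Each of them contains a trap, because the links among ordinary clusters are acyclic.

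Suppose the phase starts with $t$ traps and ends with $t'$. A trap that becomes spent leaves the walk at once and joins no later circuit. So each trap lies on at most $16h$ circuits, and there are at most $8ht$ circuits. Each part meets at least $16h$ circuits. Such a circuit either meets no other part, or has a segment leading from this part to another. Hence
\[
16ht'\le8ht+4ht',
\]
that is, $t'\le2t/3$. No trap is left after $\Lambda$ phases.

There are at most $nk$ links at any time. In step 1, we count each link once, when its head first belongs to a trap. Step 2 takes time $\tO(\mu(C))$ for a trap $C$, by Theorem~\ref{thm:flow}. Steps 3 and 4 take time $\tO(nk)$.
\end{proof}

Steps 1 and 4 produce a sequence of at most $2\Lambda$ coarsenings of the partition. We construct $f_Q$ by undoing them one at a time. Fix $Q$. The next lemma moves supply within the clusters formed by one coarsening. It may use links that were retired in that phase.

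\begin{lemma}\label{lem:gather}
Let $\cP'$ arise from $\cP$ by step 1 or step 4. Give each $C\in\cP$ an integer supply $x(C)\ge h$, and call $C'\in\cP'$ \emph{heavy} if its total supply $x(C')$ exceeds $Qh$. In time $\tO(M)$ we can choose destinations among the clusters of $\cP$, and route the supply of every $C'$ to destinations inside $C'$, so that:
\begin{enumerate}
\item if $C'$ is not heavy, its only destination is the cluster containing its hub;
\item if $C'$ is heavy, it has at most $3x(C')/(Qh)$ destinations;
\item the flow is integral and nonnegative, uses only links that start at hubs of $\cP$, and is $\tO(Q)$ on each link.
\end{enumerate}
\end{lemma}
\begin{proof}
An unchanged cluster is its own destination.

For step 1, process the absorbed clusters in reverse order of absorption. A cluster that holds more than $Qh$ units becomes a destination. Otherwise it forwards what it holds along the links that caused its absorption, at most $Q$ units on each. The original trap is the last destination. There are at most $1+x(C')/(Qh)$ destinations, and only one if $C'$ is not heavy.

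For step 4, fix a part $C'$. For each of its $h$ trees, list the members of $C'$ in order of first visit by an Euler tour. If $C'$ is not heavy, each list forms one \emph{interval}, and the destination is as prescribed.

If $C'$ is heavy, give each member $C$ the weight $\min(x(C),Qh)$, and cut each list greedily into intervals of weight between $Qh$ and $3Qh$. There are at most $x(C')/Q$ intervals in all. Make every member with $x(C)>Qh$ a destination. Then scan the other members, and make one a destination if more than half of its $h$ intervals contain no destination yet. These two rules choose at most $x(C')/(Qh)$ and $2x(C')/(Qh)$ destinations, respectively.

Every remaining member $C$ now has at least $h/2$ intervals that contain a destination. Divide its supply among them, in integer portions of at most $\lceil2x(C)/h\rceil\le3x(C)/h$. Send each portion along the tour to a destination in its interval. An interval carries at most $9Q$ units, and prefix sums give the resulting flow. By Lemma~\ref{lem:parts}, each edge of $J$ carries $\tO(Q)$ units over all parts.

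Put the flow of each edge of $J$ on the links of its segment, with a negative sign if it runs backwards. Then add a sufficiently large amount $\tO(Q)$ to every link of every circuit. This adds a circulation, and it makes the flow nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sinks}]
Run the phases, and suppose they find no small set. A \emph{routing} for a partition $\cP$ consists of a set of sink clusters, including $\{r\}$, and a nonnegative integral flow on links that start at hubs of $\cP$. Every cluster $C$ that is not a sink must have net outflow $\mu(C)$.

The last partition has no traps. Give each cluster $C$ the supply $\mu(C)$, and process the clusters in topological order. A cluster other than $\{r\}$ becomes a sink if it holds more than $Qh$ units. Otherwise it forwards them, at most $Q$ on each link. This gives a routing with at most $1+M/(Qh)$ sinks.

Suppose we have a routing for $\cP'$, and let $\cP$ be the preceding partition. Cancel all cycles and loops of the flow between the clusters of $\cP'$, and process these clusters in topological order. Let $x(C')$ be $\mu(C')$ plus the current inflow of $C'$. If $C'$ is a sink or $x(C')>Qh$, set its outflow to zero. Otherwise decrease its outflow to $x(C')$, which is possible because inflows have only decreased. By conservation, the values $x(C')$ of the heavy clusters sum to at most $M$.

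For $C\in\cP$, let $x(C)$ be $\mu(C)$ plus the flow on the links that end in $C$. Add the flow of Lemma~\ref{lem:gather}. The new sinks are the destinations inside those $C'$ that are heavy or are sinks. In any other $C'$, all the supply $x(C')$ is brought to the cluster containing the hub, and exactly this amount leaves the hub. So we have a routing for $\cP$. The number of sinks has grown by at most $3M/(Qh)$, and the flow on each link has grown by $\tO(Q)$.

After at most $2\Lambda$ such steps we reach the partition into single vertices. Let $T_Q$ be the set of sinks, so that $|T_Q|-1=O(\Lambda M/(Qh))$. For $Q=Q^*$ no cluster is ever heavy, so $r$ is the only sink. To obtain $f_Q$, replace each link by its path. An arc of capacity $c$ lies on at most $\Lambda c$ links, which gives $W_Q=\tO(Q)$. Each of the $O(\log M)$ values of $Q$ takes time $\tO(M)$.
\end{proof}

\section{The inner procedure}\label{sec:inner}

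The inner procedure decides whether one vertex can send $k$ units to a set of sinks. Its running time depends on the congestion of the given flow, and only logarithmically on the size of $G$.

\begin{theorem}\label{thm:inner}
Let $r\in T\subseteq V$, let $W$ be a positive integer, and let $0\le f\le Wc$ be an integral flow with net outflow $\mu(v)$ at every $v\notin T$. After preprocessing in time $\tO(M)$, we can do the following for any $s\notin T$ in deterministic time $\tO(Wk)$. We either find a small set, or certify that no small set contains $s$ and avoids $T$.
\end{theorem}

\begin{proof}
Let $V'=V\setminus T$, and let $c'$ be the residual capacities of $f/W$. Give each $v\in V'$ the \emph{sink capacity} $\pi(v)=\mu(v)/W+c'(v,T)$. The net flow of $f/W$ out of a set $X\subseteq V'$ is $\mu(X)/W$. Therefore
\begin{equation}\label{eq:cut}
c'(X,V'\setminus X)+\pi(X)=\out(X)\qquad\text{for all }X\subseteq V'.
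\end{equation}
From now on we work in $V'$. Push flow around cycles until the fractional pairs form a forest. This preserves \eqref{eq:cut} and completes the preprocessing.

Given $s$, we route units from $s$ into the sinks one at a time, updating $c'$ and $\pi$. After $j$ units, the left side of \eqref{eq:cut} is $\out(X)-j$ if $s\in X$, and $\out(X)$ otherwise. In particular, it is an integer. Call $v$ \emph{full} if $\pi(v)=0$. We use the algorithm of Theorem~\ref{thm:flow}, and after each unit we open all vertices that have become both full and isolated in the forest.

We claim that any closed vertex $v$ can send one unit into the sinks using only the fractional parts of the capacities in its tree. Let $X\ni v$ be a subset of this tree. The fractional parts of the capacities leaving $X$, plus $\pi(X)$, sum to an integer. If $X$ is a proper subset, the sum is clearly positive. If $X$ is the whole tree, it is positive because $\pi(X)>0$. Indeed, an isolated closed vertex is not full, and a leaf of a larger tree has nonintegral $\pi$. The claim follows from the max-flow min-cut theorem.

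Such a flow is found greedily. A vertex that is offered an amount absorbs as much as its sink allows. While some amount remains, it offers it to its further tree neighbors in turn, each time up to the fractional part of the capacity. It declines what is left. By induction on subtrees, each vertex accepts the largest possible amount. This process touches only closed vertices and creates no fractional pair.

To route a unit, we offer it to $s$ if $s$ is closed. Otherwise we call \emph{Augment}, and offer the unit to the closed end of the path. Suppose \emph{Augment} fails after $j<k$ units. Then the set $X$ reachable from $s$ consists of open vertices, and the left side of \eqref{eq:cut} is zero. So $\out(X)=j$, and $X$ is small. If all $k$ units are routed, then $\out(X)\ge k$ for every $X\subseteq V'$ containing $s$.

It remains to bound the time. A full vertex $v$ has absorbed at least $\mu(v)/W$, so the full vertices have total size at most $Wk$. Hence there are at most $W$ of them, and their degrees sum to at most $Wk$. Theorem~\ref{thm:flow} applies with $N=W$, $m'=Wk$, $F=k$ and $U=2k$, and takes time $\tO(Wk)$.

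In the greedy process only full vertices make offers. For each unit, at most $W$ offers go to vertices that are full afterwards. Any other offer is accepted entirely. So it is either the last offer of its sender, or it makes a pair at a full vertex integral, which happens once per pair. All offers thus take time $\tO(Wk)$. Finally we undo the changes to $c'$, $\pi$ and the forest, within the same time.
\end{proof}

\section{Running time analysis}\label{sec:time}

\begin{theorem}\label{thm:main}
Let $G$ be a directed graph with $n$ vertices, $m$ arcs, positive integer capacities and minimum cut value $\lambda$. A minimum cut of $G$ can be computed deterministically in time $\tO(m+n\lambda)$. In particular, a minimum cut of an unweighted directed multigraph with $m$ arcs can be computed deterministically in time $m\log^{O(1)}m$.
\end{theorem}
\begin{proof}
We first solve the decision problem. Apply Theorem~\ref{thm:sinks}, and stop if it finds a small set. Otherwise put $T_{1/2}=V$. For each $Q=1,2,4,\dots,Q^*$, apply Theorem~\ref{thm:inner} to $T_Q$ and $f_Q$, and test every $s\in T_{Q/2}\setminus T_Q$.

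Suppose $X$ is a small set. It meets $T_{1/2}$ and avoids $T_{Q^*}=\{r\}$. So for some $Q$ it meets $T_{Q/2}$ and avoids $T_Q$. The test of a vertex in $X\cap T_{Q/2}$ must then return a small set.

For each $Q$ there are $\tO(M/(Qk))$ tests. This includes $Q=1$, since $n\le M/k$. Each test takes time $\tO(Qk)$. The decision problem is therefore solved in time $\tO(M)=\tO(m+nk)$.

Now fix any root $r$. Lowering all capacities above $k$ to $k$ does not affect which cuts have value less than $k$. Such a cut exists exactly when $G$ or its reverse has a small set, depending on which side contains $r$. We try $k=1,2,4,\dots$ until a cut is found, and then determine $\lambda$ by binary search. This takes $O(\log(\lambda+2))$ decisions, all with $k\le2\lambda+1$. The decision for $k=\lambda+1$ returns a minimum cut.

In an unweighted multigraph every vertex has at least $\lambda$ outgoing arcs, so $n\lambda\le m$.
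\end{proof}

We close by explaining what it would take to remove the term $n\lambda$. Given an $s$-$t$ cut problem, add arcs of very large capacity from every vertex to $s$, and from $t$ to every vertex. A minimum cut of the new graph is a minimum $s$-$t$ cut of the old one. So a deterministic $\tO(m)$ bound for all polynomially bounded capacities would give the same bound for minimum $s$-$t$ cut. We do not prove such a bound here.

\end{document}
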